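\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\oD}{\mathring{D}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\TOP}{\mathrm{TOP}}

\begin{document}
\title{Tame and wild involutions on $S^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
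We study involutions of $S^4$ that fix a circle, without assuming local linearity. We prove that such an involution is conjugate to a linear one if and only if its fixed circle is tame. With no hypothesis on the circle, we prove that the involution is the image of the linear one under an equivariant cell-like map, and is therefore a uniform limit of conjugates of the linear involution. We also show that a semifree action of a finite group on $S^4$ with positive-dimensional fixed-point set is conjugate to a linear action if and only if that set is an unknotted sphere.
\end{abstract}

\maketitle

\section{Introduction}

Finite group actions on $4$-manifolds are usually assumed to be smooth or locally linear; see the survey \cite{Edm}. Actions by arbitrary homeomorphisms can be much less regular. Bing constructed an involution of $S^3$ that fixes a horned sphere \cite{Bing}, and there are finite groups that act on $S^4$, preserving orientation and freely away from two fixed points, but do not embed in $SO(5)$ \cite{CKS}. In dimension three, Pardon proved that every finite group action is nevertheless a uniform limit of smooth actions \cite{Par}.

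This paper concerns involutions of $S^4$ whose fixed-point set is a circle. By Smith theory, these are exactly the involutions with $1$-dimensional fixed-point set. Boyle, Chen and Conway proved that such an involution is conjugate to a linear one under two hypotheses: it is locally linear, and the circle has an equivariant tubular neighborhood \cite[Theorem 1.1]{BCC}. Our first theorem replaces both by a necessary and sufficient condition that does not mention the action.

\begin{theorem}\label{thm:tame}
Let $\tau\colon S^4\to S^4$ be a homeomorphism of order two whose fixed-point set $C$ is a circle. The following are equivalent:
\begin{enumerate}
\item $\tau$ is conjugate to the standard linear involution $\rho$;
\item $C$ is locally flat;
\item $C$ is $1$-LCC.
\end{enumerate}
\end{theorem}

Here $\rho$ is the restriction of $\operatorname{diag}(1,1,-1,-1,-1)$ to $S^4$. The circle $C$ is \emph{$1$-LCC} if every neighborhood $U$ of a point of $C$ contains a neighborhood $V$ of that point such that all loops in $V-C$ contract in $U-C$. We call $C$ \emph{tame} if it is $1$-LCC, and \emph{wild} otherwise.

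\begin{corollary}\label{cor:measure}
An involution of $S^4$ whose fixed-point set is a circle is conjugate to $\rho$ if it is locally linear, or if the circle has $2$-dimensional Hausdorff measure zero.
\end{corollary}

\subsection{An equivariant resolution theorem}

Fixed circles can be wild (Example~\ref{ex:wild}), so Theorem~\ref{thm:tame} does not account for all involutions that fix a circle. The next theorem does. Recall that a map is \emph{cell-like} if each point preimage is nonempty and contracts in each of its neighborhoods.

\begin{theorem}\label{thm:wild}
Let $\tau\colon S^4\to S^4$ be any homeomorphism of order two whose fixed-point set $C$ is a circle. There is a cell-like map $f\colon S^4\to S^4$ with $f\rho=\tau f$ that is a homeomorphism over $S^4-C$ and maps the fixed circle of $\rho$ homeomorphically onto $C$. In particular, $\tau$ is a uniform limit of conjugates of $\rho$.
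\end{theorem}

The proof in \cite{BCC} applies modified surgery to the compact exterior of the fixed circle. No such exterior is available to us. We work instead with the open manifold $Z=(S^4-C)/\tau$, keeping track of sizes near $C$.
\begin{itemize}
\item If $C$ is tame, bounded surgery in dimension five gives a controlled $h$-cobordism from $Z$ to $\R P^2\times\R^2$. A controlled disc embedding theorem shows that the two ends are homeomorphic, and the homeomorphism extends over $C$.
\item If $C$ is wild, we tame it by a plus construction supported close to $C$, and the resulting involution is linear. Two such constructions differ by a homeomorphism that is small when both supports are close to $C$. The map $f$ is a limit of composites of these homeomorphisms.
\end{itemize}

The use of bounded topology at a fixed sphere comes from high dimensions; see Anderson--Pedersen \cite{AP} and Hambleton--Pedersen \cite{HP}. Controlled disc embedding is due to Quinn \cite{Q3} and Freedman--Quinn \cite[\S\S5.4, 7.2]{FQ}. We prove the form that we need by their method, treating dual spheres as in Powell--Ray--Teichner \cite{PRT}. The plus construction is a controlled version of \cite[\S11.1]{FQ}.

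\subsection{Semifree actions on the $4$-sphere}

An action is \emph{semifree} if it is free away from its fixed-point set. A subset $C\subset S^4$ is an \emph{unknotted sphere} if $(S^4,C)$ is homeomorphic to a standard pair $(S^4,S^k)$.

\begin{theorem}\label{thm:semifree}
Let a nontrivial finite group act semifreely on $S^4$ by homeomorphisms, with fixed-point set of positive dimension. The action is conjugate to a linear action if and only if the fixed-point set is an unknotted sphere.
\end{theorem}

For locally linear involutions fixing a $2$-sphere, this is proved in \cite{BCC}. The examples in \cite{CKS} show that the statement fails for $0$-dimensional fixed-point sets.

\subsection{Open questions}

We do not treat other $4$-manifolds, or actions that are not semifree.

\begin{question}
Is every involution of a $4$-manifold with $1$-dimensional fixed-point set an equivariant cell-like image of a locally linear involution?
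\end{question}

\begin{question}
Suppose a periodic homeomorphism of $S^4$ fixes a circle and each of its powers fixes an unknotted sphere. Is it conjugate to a linear map?
\end{question}

\subsection*{Organization}
Section~\ref{sec:control} introduces control and states three technical theorems. Assuming these, Section~\ref{sec:tame} proves Theorems~\ref{thm:tame} and~\ref{thm:semifree}, and Section~\ref{sec:wild} proves Theorem~\ref{thm:wild}. The technical theorems are proved in Sections~\ref{sec:discs} and~\ref{sec:conclusion}.

\subsection*{Conventions}
Manifolds are topological and may be noncompact, disconnected or nonorientable. Immersed surfaces are generic, and embedded surfaces are locally flat. General position and the usual moves on surfaces are available in this setting \cite[Chapters 1, 2, 8, 9]{FQ}, \cite{PRT}. Connected noncompact $4$-manifolds are smoothable \cite[\S8.2]{FQ}. Homology has integer coefficients unless stated otherwise.

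\section{Control near the fixed-point set}\label{sec:control}

Section~\ref{sub:null} sets up terminology, Section~\ref{sub:complement} applies it to the complement of a fixed-point set, and Section~\ref{sub:technical} states the technical theorems.

\subsection{Null families}\label{sub:null}

\begin{notation}
Fix $k\in\{1,2\}$; the case $k=2$ is needed only for Theorem~\ref{thm:semifree}. Let $D\subset\R^{k+1}$ be the closed unit ball, with interior $\oD$ and boundary $S$. For $x\in S$, let $B(x,\eps)$ be the open $\eps$-ball about $x$ in $D$. Put $P=S^{3-k}/\pm1$ and $\pi=\pi_1(P)$. Thus $(P,\pi)$ is $(\R P^2,\Z/2)$ or $(S^1,\Z)$.
\end{notation}

\begin{definition}
A \emph{controlled manifold} is a manifold $M$ with a map $p\colon M\to\oD$ and a regular $\pi$-cover $\wt M\to M$. A subset of $M$ or $\wt M$ \emph{lies over} $U\subset D$ if its image is contained in $U$. We write $\wt M_U$ for the preimage of $U$ in $\wt M$. A countable family of compact subsets, or of maps of compact spaces, is \emph{null} if for every $\eps>0$ all but finitely many members lie over a ball $B(x,\eps)$, where $x\in S$ may depend on the member.
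\end{definition}

\begin{remark}\label{rem:stars}
A null family is locally finite. Hence, if $\{K_a\}$ and $\{L_b\}$ are null, so is the family of \emph{stars} $K_a\cup\bigcup\{L_b: L_b\cap K_a\neq\emptyset\}$. Sufficiently thin neighborhoods of the $K_a$ form a null family, as does any choice of finitely many compact subsets of each $K_a$. Finger moves, Whitney moves and tubing change a surface only within a thin neighborhood of an iterated star. Therefore finitely many rounds of these moves, each performed simultaneously on a whole family, preserve nullity. We use this without further comment.
\end{remark}

\begin{definition}
A controlled manifold $M$ is \emph{$1$-connected over $S$} if, for $j=0,1$, every null family of maps $S^j\to\wt M$, each projecting into one component of $M$, extends to a null family of maps $D^{j+1}\to\wt M$.
\end{definition}

Equivalently, each component of $M$ has simply connected preimage in $\wt M$, and for every $\eps$ there is a $\delta$ such that each of these maps lying over $B(x,\delta)$ has an extension lying over $B(x,\eps)$.

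\begin{definition}
Suppose $M$ is connected, has no boundary, and $p$ is proper. We call $M$ \emph{homologically standard} if $H_*(\wt M)\cong H_*(\wt P)$ and, for every $x\in S$, the maps $H_*(\wt M_{B(x,\eps)})\to H_*(\wt M)$ form a pro-isomorphism as $\eps\to0$.
\end{definition}

Suppose $p$ is proper and $M'\to M$ is a finite cover. We compactify $M'$ by adding $S$, taking the preimages of the balls $B(x,\eps)$ as a neighborhood basis at $x\in S$. For $k=1$ we write $\wh M=\wt M\cup S$.

When a null family of handles is attached to $M\times I$ along maps that lift to $\wt M$, the cover extends over the handles. We extend $p$ over each handle with values in the convex hull of the image of its attaching region. The two ends $M,M'$ of this cobordism agree away from a null family of compact sets. A homeomorphism $h\colon M\to M'$, with a lift to the covers, is \emph{small} if there is a null family $\{K_a\}$ in $M$ such that $h$ and its lift are the identity away from $\bigcup K_a$, and the sets $p(K_a)\cup ph(K_a)$ form a null family in $\oD$. Composites of small homeomorphisms are small. If $p$ is proper and $h$ is small, then $|ph-p|$ tends to zero at infinity.

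\subsection{The complement of the fixed-point set}\label{sub:complement}

\begin{construction}\label{cons:Z}
Let a finite group $G$ act semifreely on $X=S^4$ with fixed-point set $C\cong S^k$. Extend a homeomorphism $C\to S$ to a map $X/G\to D$, and multiply it by a function $X/G\to[0,1]$ that equals $1$ exactly on $C$. We obtain an invariant map $p\colon X\to D$ with $p^{-1}(S)=C$. It induces a proper map from the $4$-manifold $Z=(X-C)/G$ to $\oD$. We identify $C$ with $S$. The sets $p^{-1}B(x,\eps)$ form a neighborhood basis at $x\in C$, so the compactification of $X-C$ is $X$. When $k=1$ and $G=\Z/2$, we set $\wt Z=X-C$.
\end{construction}

\begin{lemma}\label{lem:complement}
Suppose $k=1$ and $G=\Z/2$, and let $U\subset X$ be open.
\begin{enumerate}
\item The map $H_j(U-C)\to H_j(U)$ is an isomorphism for $j=0,1$.
\item The controlled manifold $Z$ is homologically standard.
\item Let $\eta>0$. A loop in $U-C$ that contracts in $U$ bounds a singular disc with finitely many holes in $U-C$, such that the boundary of each hole lies over some $B(x,\eta)$.
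\end{enumerate}
\end{lemma}

\begin{proof}
Duality gives $H_j(U,U-C)\cong H_c^{4-j}(U\cap C)$. This vanishes for $j\le2$, which proves (1).

By Alexander duality, $X-C$ has the homology of $S^2$. As $U$ shrinks to $x\in C$, the reduced homology of $U$ is pro-trivial, and the sets $U\cap C$ are cofinal with the open arcs about $x$. For such an arc, $H_c^*$ is concentrated in degree one and maps isomorphically to $H^1(C)\cong H_2(X-C)$. The exact sequence of $(U,U-C)$ gives (2).

For (3), triangulate a null-homotopy finely. By (1) and the local contractibility of $X$, a small perturbation moves its $1$-skeleton off $C$. Delete the triangles that meet $C$.
\end{proof}

\subsection{Three technical results}\label{sub:technical}

In a controlled $4$-manifold that is $1$-connected over $S$, we write $\lambda$ and $\mu$ for the intersection and self-intersection numbers over $\Z\pi$. A \emph{system of duals} for surfaces $\{F_i\}$ is a null family of immersed spheres $\{\bar g_i\}$ such that $\bar g_i$ meets $\bigcup_jF_j$ in a single transverse point, which lies on $F_i$.

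\begin{definition}
Let $M$ be a controlled $4$-manifold that is $1$-connected over $S$. A \emph{disc problem} in $M$ consists of a null family of immersed discs $f_i$ with disjointly embedded boundaries in $\partial M$, and a null family of framed immersed spheres $g_i$, such that
\[
\lambda(f_i,g_j)=\delta_{ij},\qquad \lambda(g_i,g_j)=0,\qquad \mu(g_i)=0 .
\]
\end{definition}

\begin{theorem}\label{thm:discs}
For every disc problem there is a null family of disjoint embedded discs with the same framed boundaries as the $f_i$. These discs have a system of framed duals $\bar g_i$ with $\bar g_i$ homologous to $g_i$ in $\wt M$.
\end{theorem}

A cobordism on a controlled $4$-manifold $M$ without boundary is \emph{algebraically trivial} if it is obtained from $M\times I$ by attaching null families of $2$-handles and $3$-handles whose boundary matrix over $\Z\pi$ is the identity.

\begin{theorem}\label{thm:cancel}
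Let $W$ be an algebraically trivial cobordism from $M$ to $M'$. If $M$ and $M'$ are $1$-connected over $S$ and $\wt M$ is spin, then there is a small homeomorphism $M\to M'$.
\end{theorem}

\begin{theorem}\label{thm:recognition}
Let $M$ be a homologically standard controlled $4$-manifold that is $1$-connected over $S$. There is a homeomorphism $h\colon M\to P\times\oD$ such that $|\pr_2h-p|$ tends to zero at infinity.
\end{theorem}

\begin{remark}\label{rem:linear}
Let $M'\to M$ be a finite connected cover of a manifold as in Theorem~\ref{thm:recognition}, nontrivial if $k=1$. Then $h$ lifts to a homeomorphism $M'\to S^{3-k}\times\oD$, which extends by the identity on $S$ to the compactifications. The compactification of $S^{3-k}\times\oD$ is the join $S^{3-k}*S^k=S^4$. The deck group acts on $S^{3-k}$ by the antipodal map or by rotations. Hence its action on $M'\cup S$ is conjugate to a linear action on $S^4$. In particular, for $k=1$ the involution of $\wh M$ is conjugate to $\rho$.
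\end{remark}

\section{Tame fixed-point sets}\label{sec:tame}

We first deduce the linearity statements from Theorem~\ref{thm:recognition}.

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are immediate. Suppose $C$ is $1$-LCC. By Lemma~\ref{lem:complement}(3), $X-C$ is simply connected. Together with Lemma~\ref{lem:complement}(1), the $1$-LCC condition and the compactness of $C$, this shows that $Z$ is $1$-connected over $S$. By Lemma~\ref{lem:complement}(2), $Z$ is homologically standard. Apply Remark~\ref{rem:linear} to $\wh Z=X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
The fixed circle of a locally linear involution is locally flat. Suppose instead that $C$ has $2$-dimensional measure zero, and work in a smooth chart. The orthogonal projection of $C$ to any plane has area zero, so almost every translate of a given $2$-simplex misses $C$. A small translation therefore moves any piecewise linear singular disc off $C$. Thus $C$ is $1$-LCC.
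\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semifree}]
The fixed-point set of a linear action is an unknotted sphere. Conversely, suppose the fixed-point set $C$ of $G$ is an unknotted $k$-sphere.

If $k=1$, then $G$ acts freely on $X-C\simeq S^2$. Suppose an element of prime order $q$ acts trivially on $H_2(X-C)$. Since its orbit space is finite-dimensional, the Gysin sequence gives $H^j(\Z/q;\Z)\cong H^{j+3}(\Z/q;\Z)$ for large $j$, which is false. Hence $G=\Z/2$, and Theorem~\ref{thm:tame} applies.

If $k=2$, then $X-C\simeq S^1$, so $Z$ is an aspherical manifold. The group $\pi_1(Z)$ is thus torsion-free and virtually infinite cyclic, and so it is $\Z$. Let $\wt Z$ be the universal cover. Each point of $C$ has arbitrarily small neighborhoods $V$ for which $V-C\to X-C$ is a homotopy equivalence, and the preimage of $V-C$ in $\wt Z$ is contractible. Hence $Z$ is homologically standard and $1$-connected over $S$. Apply Remark~\ref{rem:linear} to the cover $X-C\to Z$.

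If $k=3$, an element that preserves the two sides of $C$ can be redefined to be the identity on one of them, so it is trivial by Newman's theorem. Hence $G$ is generated by an involution $\tau$ that exchanges the sides. Take $C$ to be the equator, and let $r$ be the reflection in it. The map that equals the identity on one hemisphere and $r\tau$ on the other conjugates $\tau$ to $r$.
\end{proof}

\section{Wild fixed-point sets}\label{sec:wild}

This section proves Theorem~\ref{thm:wild}. Throughout, $k=1$ and $\tau$ is an involution of $X=S^4$ that fixes a circle $C$. We begin with an example of a standard kind.

\begin{example}\label{ex:wild}
Let $\beta\subset\{x_1>0\}\subset\R^3$ be an arc whose complement is not simply connected \cite{FA}. Extend it to an arc $\alpha$ through the origin with $-\alpha=\alpha$. Arcs do not locally separate $\R^3$, so $\pi_1(\R^3-\alpha)$ surjects onto $\pi_1(\R^3-\beta)$. By the Andrews--Curtis theorem \cite{AC}, the suspension of $S^3/\alpha$ is homeomorphic to $S^4$. The map $x\mapsto-x$ induces an involution of this suspension that fixes a circle with complement $(\R^3-\alpha)\times\R$. This complement is not simply connected, so the involution is not conjugate to $\rho$.
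\end{example}

\subsection{A controlled plus construction}

We carry out infinitely many plus constructions at once, on a disjoint union of copies of $Z$. Nullity in the disjoint union then supplies estimates that are uniform in the copy.

\begin{proposition}\label{prop:plus}
There are cobordisms $W_n$ from $Z$ to manifolds $M_n$, for $n\ge1$, such that $\bigsqcup_nW_n$ is algebraically trivial and $\bigsqcup_nM_n$ is $1$-connected over $S$. Each $\wt M_n$ is spin, and each $\wh M_n$ is equivariantly homeomorphic to $(S^4,\rho)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the attaching circles.} Triangulate $Z$ and $\oD$ so that the simplices form null families. Let $L$ and $L'$ be the $1$-skeleta of $\wt Z$ and $\oD$. Approximate $p|_L$ by a cellular map $r\colon L\to L'$ such that the sets $p(e)\cup r(e)$, for edges $e$ of $L$, form a null family. By Lemma~\ref{lem:complement}(1), points of $\wt Z$ that are close to the same point of $C$ are joined by short paths in $\wt Z$. So there is a map $s\colon L'\to\wt Z$ such that the sets $e'\cup ps(e')$, for edges $e'$ of $L'$, form a null family. For the same reason there is a null family of paths $w_v$ from $v$ to $sr(v)$, one for each vertex $v$ of $L$.

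Let $\gamma_1,\gamma_2,\dots$ enumerate the loops
\[
e\cdot w_{v'}\cdot sr(e)^{-1}\cdot w_v^{-1}\quad(e=[v,v']\text{ an edge of }L),\qquad
s(\partial\sigma)\quad(\sigma\text{ a triangle of }\oD).
\]
They form a null family with the following property.
\begin{itemize}
\item[$(*)$] For all $n$ and $\eps$ there is an $\eta>0$ such that every loop in $\wt Z$ over $B(x,\eta)$ contracts over $B(x,\eps)$ once discs are attached along the $\gamma_i$ with $i\ge n$.
\end{itemize}
Indeed, move the loop into $L$ and call it $\ell$. The discs of the first kind give a homotopy from $\ell$ to $sr(\ell)$. The loop $r(\ell)$ contracts in $\oD$ near $x$, so the discs of the second kind contract $sr(\ell)$. For small $\eta$, all discs used lie near $x$ and have index at least $n$.

\emph{Step 2: the $2$-handles.} Project the $\gamma_i$ to $Z$ and perturb them to disjoint embedded circles. Since $H_1(\wt Z)=0$, the manifold $\wt Z\subset S^4$ has a unique spin structure, which is therefore preserved by $\tau$ up to orientation. So we can frame each circle in such a way that the spin structure extends over $2$-handles attached along both lifts. Attach $2$-handles to the $n$th copy of $Z\times I$ along the circles with $i\ge n$. Each circle is used in finitely many copies, so all these handles together form a null family. Let $N$ be the upper end of the resulting disjoint union of cobordisms. Its cover $\wt N$ is spin.

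We claim that $N$ is $1$-connected over $S$. The condition on paths follows from Lemma~\ref{lem:complement}(1) and general position. A loop in $\wt N$ over $B(x,\delta)$ can be moved off the handles into a copy of $\wt Z$. It then contracts in $X$ over $B(x,\eps)$, provided $\delta$ is small, and this bound on $\delta$ does not depend on the copy. By Lemma~\ref{lem:complement}(3) and $(*)$, it contracts in the cover of the cobordism over $B(x,2\eps)$. The cobordism is obtained from $N$ by attaching $3$-handles, so general position moves the contraction into $\wt N$. The same argument without size estimates contracts an arbitrary loop. This proves the claim.

\emph{Step 3: the $3$-handles.} Let $\{B_a\}$ be the belt spheres in $N$. By Lemma~\ref{lem:complement}(1), lifts of the attaching circles bound a null family of singular oriented surfaces in the copies of $\wt Z$. Their interiors miss all the circles by general position. Cap them off with parallels of the cores. By the claim, the resulting closed surfaces are homologous in $\wt N$ to a null family of immersed spheres $A_a$. These satisfy $\lambda(A_a,B_b)=\delta_{ab}$. Since $\wt N$ is spin, cusp homotopies make them framed.

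Remove from $N$ a small ball around a regular point of each $A_a$. The punctured $A_a$ and the $B_a$ form a disc problem. Theorem~\ref{thm:discs} replaces the $A_a$ by disjoint framed embedded spheres with a system of duals homologous to the $B_a$. In particular, $\lambda(A_a,B_b)=\delta_{ab}$ still holds. Attach $3$-handles along these spheres. This gives an algebraically trivial cobordism $\bigsqcup W_n$. Tubing into the duals moves null-homotopies in $N$ off the $A_a$, so the upper end $\bigsqcup M_n$ is $1$-connected over $S$.

\emph{Step 4: homology.} The inclusions $\wt Z\to\wt W_n\leftarrow\wt M_n$ are homology equivalences. Hence $\wt M_n$ is spin and has the homology of $S^2$. Fix $x\in S$ and a ball $U=B(x,\eps)$. Choose $V=B(x,\delta)$ so small that a sufficiently large iterated star of each handle meeting $p^{-1}(V)$ lies over $U$. A relative cycle of $(\wt W_n,\wt Z)$ over $V$ is represented by a cellular cycle in the handles near $x$. There are no nonzero cellular $3$-cycles, and each $2$-handle is the algebraic boundary of its partner, which lies over $U$. Thus $H_*((\wt W_n)_V,\wt Z_V)\to H_*((\wt W_n)_U,\wt Z_U)$ is zero. The dual handles give the same statement with $M_n$ in place of $Z$. By Lemma~\ref{lem:complement}(2), $M_n$ is homologically standard. Remark~\ref{rem:linear} now identifies $\wh M_n$.
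\end{proof}

The next lemma is a uniqueness statement for this construction. Put $D_\eps=\{y:|y|\le1-\eps\}$. For large $n$, no handle of $W_n$ meets $p^{-1}(D_\eps)$, so $M_n$ agrees with $Z$ over $D_\eps$.

\begin{lemma}\label{lem:cauchy}
For every $\eps>0$ and all sufficiently large $m,n$, there is an equivariant homeomorphism $h\colon\wh M_m\to\wh M_n$ that is the identity over $D_\eps$ and on $S$, and satisfies $|ph-p|<\eps$.
\end{lemma}

\begin{proof}
Otherwise there are an $\eps$ and strictly increasing sequences $m_j,n_j$ for which no such homeomorphism exists. Consider the cobordism
\[
\bigsqcup_j\,W_{m_j}\cup_ZW_{n_j}\quad\text{from}\quad\bigsqcup_jM_{m_j}\quad\text{to}\quad\bigsqcup_jM_{n_j}.
\]
It is built from the dual handles of the $W_{m_j}$ followed by the handles of the $W_{n_j}$. By general position we may attach all $2$-handles first and all $3$-handles afterwards. The boundary matrix is then block triangular with identity blocks on the diagonal. Each entry of the remaining block counts intersections of an attaching sphere from the second group with a belt sphere from the first. For each such point, slide the $3$-handle along an arc in the belt sphere and over the $3$-handle paired with that belt sphere, so as to cancel the point algebraically. These slides take place in a null family of sets, and they make the cobordism algebraically trivial.

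Theorem~\ref{thm:cancel} gives a small homeomorphism between the two ends. On the $j$th component it extends by the identity on $S$. Only finitely many members of a null family fail to lie over an $(\eps/2)$-ball centered on $S$, and these meet only finitely many components. So for large $j$ this homeomorphism has the stated properties, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wild}}

\begin{proof}
By Lemma~\ref{lem:cauchy}, after passing to a subsequence we have equivariant homeomorphisms $h_n\colon\wh M_n\to\wh M_{n+1}$ that are the identity over $D_{2^{-n}}$ and on $S$, with $|ph_n-p|<2^{-n}$. We may assume that $M_m$ agrees with $Z$ over $D_{2^{-n}}$ for all $m\ge n$. Identify $\wh M_1$ with $(S^4,\rho)$ and put $H_n=h_{n-1}\cdots h_1$. The maps $pH_n$ converge uniformly to a continuous invariant map $\bar p\colon S^4\to D$.

If $|\bar p(z)|<1$, then near $z$ the maps $H_n$ eventually take values in $\wt Z$ and are independent of $n$. Let $f(z)$ be this stable value. If $\bar p(z)\in S=C$, put $f(z)=\bar p(z)$. The map $f\colon S^4\to X$ is equivariant and satisfies $pf=\bar p$. It is continuous, because the sets $p^{-1}B(x,\eps)$ form a neighborhood basis at $x\in C$. It is the identity on $S$. Each $H_n$ is bijective, and each point of $\wt Z$ is fixed by $h_n$ for all large $n$. Hence $f$ is bijective over $X-C$, and by compactness it is a homeomorphism over $X-C$.

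It remains to show that $F=f^{-1}(x)=\bar p^{-1}(x)$ is cell-like for $x\in C$. The sets $\bar p^{-1}B(x,\eps)$ form a neighborhood basis of $F$. Given $\eps$, choose $\delta<\eps/2$ as in the $1$-connectedness of $\bigsqcup M_n$, applied to $\eps/2$. Choose $n$ with $|pH_n-\bar p|<\delta/2$. For $j=0,1$, the homeomorphism $H_n$ carries a map $S^j\to\bar p^{-1}B(x,\delta/2)$ to a map into $\wh M_n$ over $B(x,\delta)$. Since $\wh M_n$ is a linear sphere, a small homotopy moves this map off the fixed circle. It then contracts over $B(x,\eps/2)$. Applying $H_n^{-1}$ contracts the original map in $\bar p^{-1}B(x,\eps)$.

Thus every point preimage of $f$ has property $UV^1$. We use two standard facts \cite{Lac}. First, a proper surjection of manifolds with $UV^1$ point preimages induces isomorphisms on $\pi_0$ and $\pi_1$ over every open set. Second, a finite-dimensional $UV^1$ compactum with the \v Cech cohomology of a point is cell-like. By the first, $S^4-F=f^{-1}(X-\{x\})$ is connected and simply connected. Alexander duality gives $\check H^j(F)=0$ for $j\ge2$, and property $UV^1$ gives the vanishing of reduced cohomology in degrees $0$ and $1$. So $F$ is cell-like.

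Finally, a cell-like map between closed $4$-manifolds is a uniform limit of homeomorphisms \cite{Q3}. If $\varphi_n\to f$, then $\varphi_n\rho$ and $\tau\varphi_n$ both converge uniformly to $f\rho=\tau f$. Hence $\varphi_n\rho\varphi_n^{-1}\to\tau$ uniformly.
\end{proof}

\section{Controlled disc embedding}\label{sec:discs}

This section proves Theorem~\ref{thm:discs}. The idea is to construct pairwise disjoint compact regions in finitely many rounds, and to apply Freedman's theory inside each region separately.

\subsection{Capped gropes}

All gropes are disc-like, framed and properly immersed: their bodies are disjointly embedded and their caps miss the bodies. The height of a grope is the number of surface stages. We use the following results.
\begin{itemize}
\item[(G1)] \emph{Contraction and push-off} \cite[\S2.3]{FQ}. A capped surface can be contracted, within any neighborhood, to an immersed disc with the same framed boundary. Surfaces meeting its caps can be pushed off the contraction within that neighborhood. The only new intersections are among the surfaces that were pushed off.
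\item[(G2)] \emph{The groups $\Z/2$ and $\Z$ are good} \cite[\S2.9]{FQ}, \cite{DET}. Given a capped grope of height two and a homomorphism from its fundamental group to $\pi$, any neighborhood of the grope contains an immersed disc with the same framed boundary whose double point loops map trivially to $\pi$.
\item[(G3)] \emph{Disc embedding for capped gropes} \cite[Theorem 3.4]{CP}. Let $H$ be a capped grope of height at least $1.5$ in a compact oriented $4$-manifold $Q$, attached to $\partial Q$. Let $H^1$ be its base surface and $\nu H$ a regular neighborhood of $H$. If the image of $\pi_1(\nu H-H^1)\to\pi_1(Q-H^1)$ is good, for instance cyclic, then $Q$ contains an embedded disc with the same framed boundary as $H$.
\end{itemize}

For the rest of this section, $M$ is $1$-connected over $S$. If a null family of surfaces has a system of duals, then its exterior is again $1$-connected over $S$: tube null-homotopies into the duals. The same holds for capped gropes with duals that meet only the base surfaces, after first pushing intersections down to the base.

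We also need Casson's lemma. If null families of discs $f_i$ and spheres $g_i$ satisfy $\lambda(f_i,g_j)=\delta_{ij}$, then regular homotopies make the $g_i$ a system of duals for the $f_i$. Indeed, the excess points are paired by a null family of Whitney circles, and these bound a null family of immersed discs, which we frame by boundary twisting. Push the $f_i$ off the interiors of these discs across the arcs on the $f_i$, and the $g_i$ across the arcs on the $g_i$. The Whitney moves now create no intersections between the two families.

\begin{lemma}\label{lem:tori}
Let $\{d_l\}$ be a null family of immersed discs in $M$ with disjointly embedded boundaries in $\partial M$. Let $\{T_l\}$ be a null family of disjoint framed embedded tori that lift to $\wt M$, such that $T_l$ meets $\bigcup d_m$ in a single transverse point, lying on $d_l$. Suppose a nonseparating curve on each $T_l$ bounds a framed immersed cap with interior disjoint from $T_l$, and that these caps form a null family. Then the $d_l$ are the discs of a disc problem whose spheres are homologous to the $T_l$ in $\wt M$.
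\end{lemma}

\begin{proof}
Surger $T_l$ along its cap. The resulting framed sphere is homologous to $T_l$ in $\wt M$, which gives the required values of $\lambda$. Each double point of the cap produces four double points of the sphere, two of each sign. They have the same group element because $T_l$ lifts, so $\mu$ vanishes.
\end{proof}

The lemma applies to Clifford tori at the double points of a family of surfaces or gropes with framed duals, taking $M$ to be the exterior of a thin neighborhood of that family. The cap is a meridional disc, pushed down if necessary and tubed into a dual.

\begin{lemma}\label{lem:stage}
Given a disc problem $(f_i,g_i)$, there is a null family of disjoint framed embedded oriented surfaces $F_i$ of positive genus with the same framed boundaries as the $f_i$. They have a system of framed duals regularly homotopic to the $g_i$. Moreover, a symplectic basis of curves on each $F_i$ bounds framed caps in the exterior $E$ of $\bigcup F_i$. These caps are the discs of a disc problem in $E$ whose spheres are null-homologous in $\wt M$.
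\end{lemma}

\begin{proof}
By Casson's lemma, assume the $g_i$ are duals for the $f_i$. Remove each double point of $\bigcup f_i$ by tubing into a parallel copy of some $g_j$. All new double points come from the $g_j$. Hence $\lambda(f_i,f_j)=0$ for $i\neq j$, $\mu(f_i)=0$, and still $\lambda(f_i,g_j)=\delta_{ij}$. Apply Casson's lemma again. Pair the double points of $\bigcup f_i$ by Whitney circles, and tube along one arc of each circle. Add a trivial tube if necessary. This gives the surfaces $F_i$. They lift to $\wt M$ and have the $g_i$ as duals.

Choose symplectic bases. The curves bound a null family of immersed caps. Correct their framings by boundary twisting, and tube them off $\bigcup F_i$ using the duals. For a dual pair of basis curves $a,b$, let $T_a$ be the normal circle bundle of $F_i$ restricted to a parallel of $b$, and define $T_b$ symmetrically. Choose these tori at different small radii, so that they are disjoint. Then $T_a$ meets the caps in a single point, which lies on the cap of $a$. A parallel of the cap of $b$ is a framed cap for $T_a$. The torus $T_a$ lifts to $\wt M$, where it bounds a solid torus. Apply Lemma~\ref{lem:tori} in $E$.
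\end{proof}

To separate infinitely many surfaces in finitely many rounds, we divide them into colors.

\begin{lemma}\label{lem:color}
A null family $\{K_a\}$ can be partitioned into finite \emph{clusters}, each given one of $2k+2$ colors, so that the unions of the clusters form a null family and distinct clusters of the same color have disjoint unions.
\end{lemma}

\begin{proof}
Choose $0=r_0<r_1<\dots\to1$ such that every $p(K_a)$ meeting $\{|y|<r_j\}$ is contained in $\{|y|<r_{j+1}\}$. Put $K_a$ in layer $j$ if $\min_{K_a}|p|\in[r_j,r_{j+1})$. Each layer is finite, and members of layers whose indices differ by at least two are disjoint. The members of layer $j$ lie over balls $B(x_a,\eps_j)$ with $\eps_j\to0$.

The sphere $S$ has arbitrarily fine finite closed covers that are unions of $k+1$ subfamilies of pairwise disjoint sets. For each $j$ choose such a cover in which distinct sets of one subfamily are more than $2\eps_j$ apart. Use the trivial cover for small $j$, and let the mesh tend to zero sufficiently slowly. Assign each $K_a$ in layer $j$ to a set of the $j$th cover containing $x_a$. This defines the clusters. The color records the parity of $j$ and the subfamily.
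\end{proof}

\begin{proposition}\label{prop:gropes}
Given a disc problem $(f_i,g_i)$ and $h\ge1$, there is a null family of capped gropes of height $h$ with the same framed boundaries as the $f_i$, such that:
\begin{enumerate}
\item all caps are pairwise disjoint, and their double point loops lift to $\wt M$;
\item the gropes have a system of framed duals $\bar g_i$ meeting only the base surfaces, with $\bar g_i$ homologous to $g_i$ in $\wt M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:stage} a total of $h+4$ times, each time to the disc problem produced by the previous application. This gives capped gropes of height $h+4$. Apply Casson's lemma to the last disc problem, so that the caps have duals too. The duals of each stage lie in the exterior of the earlier stages. Using them, tube the duals of the base surfaces off the second stage, then off the third, and so on up to the caps. Only null-homologous spheres have been added, so (2) holds. All remaining moves take place near stages above the base and preserve (2).

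Consider the subgropes of height two at the top. Apply Lemma~\ref{lem:color} to the $m$-fold stars of thin neighborhoods of these subgropes, where $m$ is a constant depending only on the number of colors. Treat the colors in turn. At each turn, simultaneously contract the top surface stage of all subgropes of the current color, and push off the caps of later colors by (G1). At the end the subgropes have become capped surfaces, and those of different colors are disjoint. There were $2k+2$ rounds, so for suitable $m$ each capped surface lies in the $m$-fold star of the original subgrope. Hence different clusters of the same color are disjoint as well.

The clusters now have disjoint neighborhoods forming a null family, and each cluster is finite. Within each neighborhood, contract the capped surfaces one at a time, pushing off the caps of those not yet contracted. We obtain gropes of height $h+2$ with pairwise disjoint caps. The new subgropes of height two at the top have disjoint neighborhoods. Apply (G2) in each of them, using the homomorphism that classifies $\wt M$.
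\end{proof}

\subsection{Proof of Theorem~\ref{thm:discs}}

\begin{proof}
Apply Proposition~\ref{prop:gropes} with $h=3$. The exterior $E$ of the gropes is $1$-connected over $S$. Choose one double point loop for each double point of a cap, and push these loops to $\partial E$. They lift to $\wt M$, so they bound a null family of immersed discs $d_l$ in $E$. Lemma~\ref{lem:tori}, applied to the Clifford tori at the double points, makes the $d_l$ part of a disc problem in $E$. Its spheres are null-homologous in $\wt M$.

Apply Proposition~\ref{prop:gropes} to this problem with $h=1$. The loops now bound pairwise disjoint capped surfaces $\Delta_l$ in $E$, which lift to $\wt M$ and have framed duals that are null-homologous in $\wt M$. Push down and tube into these duals to move the $\bar g_i$ off the $\Delta_l$.

Let $H$ be a subgrope of height two attached to a base surface. In the exterior of the base surfaces, take a thin compact neighborhood $Q_H$ of the union of $H$ and the $\Delta_l$ attached to it. The $Q_H$ are pairwise disjoint, form a null family, and miss the $\bar g_i$. Each $Q_H$ lifts to $\wt M$ and is therefore orientable. The group $\pi_1(\nu H-H^1)$ is generated by a meridian of $H^1$ and the double point loops, and these loops contract in $Q_H-H^1$. So its image in $\pi_1(Q_H-H^1)$ is cyclic.

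By (G3), each $Q_H$ contains an embedded disc with the same framed boundary as $H$. Surger the base surfaces along these discs, using one curve from each dual pair. The result is the required family of discs, with duals $\bar g_i$.
\end{proof}

\section{Cancellation and recognition: conclusion of the proof}\label{sec:conclusion}

It remains to prove Theorems~\ref{thm:cancel} and~\ref{thm:recognition}.

\subsection{Proof of Theorem~\ref{thm:cancel}}

We adapt the argument of \cite[\S7.1]{FQ}.

\begin{proof}
The middle level $N$ of $W$ is obtained from $M$ by surgery on a null family of circles, so it is $1$-connected over $S$. The cover $\wt N$ is spin because $H_*(\wt W,\wt M)=0$. Let $A=\{A_i\}$ be the attaching spheres of the $3$-handles and $B=\{B_i\}$ the belt spheres of the $2$-handles. Then $\lambda(A_i,B_j)=\delta_{ij}$. The attaching circles of the $2$-handles bound a null family of singular discs in $M$. Together with parallels of the cores, these give a system of duals $B^*$ for $B$. Using $M'$, we similarly obtain duals $A^*$ for $A$.

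We arrange that $A^*$ misses $B$. Add parallel copies of the $A_j$ to the $A_i^*$ so that $\lambda(A_i^*,B_j)=0$ for all $i,j$; the $A_i^*$ remain duals for $A$. Choose a null family of Whitney discs for $A^*\cap B$. Tube their interiors off $B$ using $B^*$, and correct their framings by twisting along the arcs on $A^*$. Push $A$ off these discs by finger moves across the arcs on $B$. This is a small ambient isotopy of $A$. Whitney moves now make $A^*$ disjoint from $B$ while keeping it dual to $A$. Repeat with the roles of $A$ and $B$ exchanged, choosing the finger moves of $B$ to miss $A^*$.

Now $A^*\cup B^*$ is a system of duals for $A\cup B$. Since $\wt N$ is spin, cusp homotopies make these duals framed. Pair the excess points of $A\cap B$ by a null family of Whitney discs. Twist and tube into the duals, so that these discs are framed and lie in the exterior of $A\cup B$. Take a Clifford torus at one corner of each disc. By Lemma~\ref{lem:tori} and Theorem~\ref{thm:discs}, we may replace the discs by a null family of disjoint embedded framed Whitney discs in this exterior.

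The Whitney moves form a small ambient isotopy, after which $A_i\cap B_j$ is a single point for $i=j$ and is empty otherwise. The sets $A_i\cup B_i$ then have a null family of disjoint neighborhoods, each a punctured $S^2\times S^2$. Surgery on either sphere turns this neighborhood into a $4$-ball, so the identity on its boundary extends to a homeomorphism between the two results. Since $M$ and $M'$ are obtained from $N$ by surgery on $B$ and on $A$ respectively, we obtain a small homeomorphism $M\to M'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:recognition}}

\begin{proof}
\emph{Step 1: $M$ is homotopy equivalent to $P$.} For $k=2$ this holds because $\wt M$ is contractible. For $k=1$ we have $\wt M\simeq S^2$, and there is an equivariant map $S^2\to\wt M$. Let $w\in H^1(M;\Z/2)$ classify the cover. The Gysin sequence and the finite dimensionality of $M$ show that $w^2$ is nonzero and is the transfer of the generator of $H^2(\wt M;\Z/2)$. The same holds for $\R P^2$, so the equivariant map has odd degree. In particular, the deck transformation acts on $H_2(\wt M)$ by $-1$. Modifying the map equivariantly on the two hemispheres therefore changes its degree by any even integer. So we can arrange degree one, and then $\R P^2\to M$ is a homotopy equivalence.

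\emph{Step 2: a bounded homotopy equivalence.} Choose a homotopy equivalence $u\colon M\to P$, and put $F=(u,p)\colon M\to P\times\oD$. Let $Y$ be the mapping cylinder of $F$. Fix $x\in S$, and let $U$ run over the balls $B(x,\eps)$. Each $\wt Y_U$ is homotopy equivalent to $\wt P$. By hypothesis, the system $\wt M_U$ is pro-$1$-connected and $H_*(\wt Y_U,\wt M_U)$ is pro-trivial. The eventual Hurewicz theorem \cite[\S5]{Q1} then gives, for each $U$, a smaller ball $V$ such that every map $(D^j,S^{j-1})\to(\wt Y_V,\wt M_V)$ with $j\le5$ deforms, relative to its boundary and within $\wt Y_U$, into $\wt M_U$. By compactness of $S$, this holds uniformly in $x$.

Smooth $M$, and triangulate $M$ and $P\times\oD$ with null families of simplices. Induction over the skeleta constructs a homotopy inverse of $F$, and homotopies from the two composites to the identity, for which the tracks of the simplices form null families. For the finitely many large simplices we use that $F$ is a homotopy equivalence.

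Choose $0<r_1<r_2<\dots\to1$ such that, for $n\ge2$, the image in $\oD$ of any track meeting $\{|p|\ge r_n\}$ has diameter less than $1/n$ and misses $\{|y|\le r_{n-1}\}$. Identify $\oD$ with $\R^{k+1}$ by a radial homeomorphism taking radius $r_n$ to radius $n$. The tracks then have uniformly bounded diameter in $\R^{k+1}$. Thus $F$ is a bounded homotopy equivalence over $\R^{k+1}$. Conversely, locally finite families of bounded diameter over $\R^{k+1}$ are null over $D$.

\emph{Step 3: a bounded $h$-cobordism.} The map $F\times\mathrm{id}_\R$ defines an element of the bounded structure set $\mathcal S^b$ of the $5$-manifold $P\times\R^{k+2}$ over $\R^{k+2}$. For $\pi=\Z/2$ and $\pi=\Z$, the groups $\operatorname{Wh}(\pi)$, $\wt K_0(\Z\pi)$ and $K_{-j}(\Z\pi)$, $j\ge1$, all vanish; see \cite{Car} for the negative groups of $\Z/2$. Hence decorations on $L$-groups are immaterial, and $\mathcal S^b$ classifies structures up to bounded homeomorphism \cite{Ped86}. Product with $\R^{m}$ identifies $L_{n-m}(\Z\pi)$ with the bounded $L$-group of dimension $n$ over $\R^m$ \cite{Ran}. The bounded surgery exact sequence \cite{FP} therefore reads
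\[
[P\times(I,\partial I),G/\TOP]\to L_{4-k}(\Z\pi)\to\mathcal S^b\to[P,G/\TOP]\to L_{3-k}(\Z\pi).
\]
The outer maps are the ordinary surgery obstructions, and the $L$-groups carry the orientation character of $P$. We use their values from \cite[Chapter 13A]{Wall}.
\begin{itemize}
\item For $k=1$, we have $L_3(\Z[\Z/2],-)=0$. The nonzero element of $[\R P^2,G/\TOP]=\Z/2$ is connected sum with the Kervaire problem $T^2\to S^2$. It has Arf invariant one in $L_2(\Z[\Z/2],-)=\Z/2$.
\item For $k=2$, we have $[S^1,G/\TOP]=0$. The Kervaire problem on $S^1\times I$ generates $L_2(\Z[\Z])=\Z/2$.
\end{itemize}
In both cases $\mathcal S^b$ is a point. So there is a homeomorphism $\Phi\colon M\times\R\to P\times\R^{k+2}$ that commutes with the maps to $\R^{k+2}$ up to bounded error. Since $[P,\TOP/O]=0$, a small isotopy makes $\Phi$ a diffeomorphism \cite{KS}. In particular, $\wt M$ is spin.

For large $t$, let $W$ be the region between $M\times\{0\}$ and $M'=\Phi^{-1}(P\times\R^{k+1}\times\{t\})$. The product structure on either side of $W$ retracts that side boundedly onto the adjacent end of $W$. Composing this retraction with the deformation along the other product structure deforms $W$ boundedly into its other end. So $W$ is a smooth bounded $h$-cobordism over $\R^{k+1}$.

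\emph{Step 4: simplifying the handles.} We follow the proof of the bounded $h$-cobordism theorem \cite{Ped86} up to the Whitney trick, and recall why these steps work in dimension five. Start with a handle decomposition of $W$ whose handles have bounded size.

Let $j\in\{0,1\}$, and suppose there are no handles of index less than $j$. Deform the core of each $j$-handle into $M$. The core and its deformed copy form a $j$-sphere that runs once over this handle and over no other $j$-handle, and that contracts in a set of bounded size. By general position with respect to cores and cocores, these spheres and contractions can be moved into the level above the $(j+1)$-handles. There the contractions can be made into disjoint embedded discs; for $j=1$, push the double points off the free boundaries. Along each disc, introduce a cancelling pair of handles of indices $j+1$ and $j+2$. Cancel the original $j$-handle against the new $(j+1)$-handle. Doing this for $j=0,1$, and then for the dual decomposition, leaves only $2$-handles and $3$-handles, still of bounded size.

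The boundary map is now an isomorphism in the category of free $\Z\pi$-modules parametrized by $\R^{k+1}$ and bounded morphisms. The group $K_1$ of this category is $K_{-k}(\Z\pi)=0$ \cite{Ped84}. Thus, after adding cancelling pairs and matching the two sets of handles by a bounded bijection, the boundary matrix is a finite product of block elementary matrices. Each factor is removed by one round of handle slides of bounded size.

So $W$ is boundedly homeomorphic, relative to $M$, to an algebraically trivial cobordism. Its upper end $M'$ is boundedly homeomorphic to $P\times\R^{k+1}$, and hence is $1$-connected over $S$. Theorem~\ref{thm:cancel} gives a small homeomorphism $M\to M'$. Its composite with $M'\cong P\times\oD$ is the required homeomorphism $h$.
\end{proof}

\begin{thebibliography}{BKKPR}

\bibitem[AP]{AP} D.~R. Anderson and E.~K. Pedersen, \emph{Semifree topological actions of finite groups on spheres}, Math. Ann. 265 (1983).

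\bibitem[AC]{AC} J.~J. Andrews and M.~L. Curtis, \emph{$n$-space modulo an arc}, Ann. of Math. 75 (1962).

\bibitem[BKKPR]{DET} S.~Behrens, B.~Kalm\'ar, M.~H. Kim, M.~Powell and A.~Ray (eds.), \emph{The disc embedding theorem}, Oxford University Press, 2021.

\bibitem[Bin]{Bing} R.~H. Bing, \emph{A homeomorphism between the $3$-sphere and the sum of two solid horned spheres}, Ann. of Math. 56 (1952).

\bibitem[BCC]{BCC} K.~Boyle, W.~Chen and A.~Conway, \emph{Involutions on $S^4$}, arXiv:2512.22724.

\bibitem[Car]{Car} D.~W. Carter, \emph{Lower $K$-theory of finite groups}, Comm. Algebra 8 (1980).

\bibitem[CP]{CP} J.~C. Cha and M.~Powell, \emph{Casson towers and slice links}, Invent. Math. 205 (2016).

\bibitem[CKS]{CKS} W.~Chen, S.~Kwasik and R.~Schultz, \emph{Finite symmetries of $S^4$}, arXiv:1412.5901.

\bibitem[Edm]{Edm} A.~L. Edmonds, \emph{A survey of group actions on $4$-manifolds}, arXiv:0907.0454.

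\bibitem[FP]{FP} S.~C. Ferry and E.~K. Pedersen, \emph{Epsilon surgery theory}, in Novikov conjectures, index theorems and rigidity, Vol.~2, Cambridge University Press, 1995.

\bibitem[FA]{FA} R.~H. Fox and E.~Artin, \emph{Some wild cells and spheres in three-dimensional space}, Ann. of Math. 49 (1948).

\bibitem[FQ]{FQ} M.~H. Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[HP]{HP} I.~Hambleton and E.~K. Pedersen, \emph{Bounded surgery and dihedral group actions on spheres}, J. Amer. Math. Soc. 4 (1991).

\bibitem[KS]{KS} R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Princeton University Press, 1977.

\bibitem[Lac]{Lac} R.~C. Lacher, \emph{Cell-like mappings and their generalizations}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem[Par]{Par} J.~Pardon, \emph{Smoothing finite group actions on three-manifolds}, Duke Math. J. 170 (2021).

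\bibitem[Ped84]{Ped84} E.~K. Pedersen, \emph{On the $K_{-i}$ functors}, J. Algebra 90 (1984).

\bibitem[Ped86]{Ped86} E.~K. Pedersen, \emph{On the bounded and thin $h$-cobordism theorem parameterized by $\R^k$}, in Transformation groups, Pozna\'n 1985, Lecture Notes in Math. 1217, Springer, 1986.

\bibitem[PRT]{PRT} M.~Powell, A.~Ray and P.~Teichner, \emph{The $4$-dimensional disc embedding theorem and dual spheres}, arXiv:2006.05209.

\bibitem[Qui79]{Q1} F.~Quinn, \emph{Ends of maps, I}, Ann. of Math. 110 (1979).

\bibitem[Qui82]{Q3} F.~Quinn, \emph{Ends of maps, III: dimensions $4$ and $5$}, J. Differential Geom. 17 (1982).

\bibitem[Ran]{Ran} A.~Ranicki, \emph{Lower $K$- and $L$-theory}, Cambridge University Press, 1992.

\bibitem[Wal]{Wall} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, 2nd ed., American Mathematical Society, 1999.

\end{thebibliography}
\end{document}
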